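\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\eee}{\mathcal E}
\newcommand{\ggg}{\mathcal G}
\newcommand{\ddd}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\mob}{\mathfrak m}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\supp}{\operatorname{supp}}
\def\<{\langle}
\def\>{\rangle}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{defin}{Definition}[section]
\newtheorem{corollary}[defin]{Corollary}
\newtheorem{lemma}[defin]{Lemma}
\newtheorem{proposition}[defin]{Proposition}

\begin{document}
\title{Eyring--Kramers law for the Ising model at fixed temperature in dimension $d\geq3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Glauber dynamics of the zero-field Ising model on a torus of side $L$, in any dimension $d\geq3$. At a low but fixed temperature, we prove that its spectral gap is equivalent, as $L\to\infty$, to a constant times $L^{-2}\exp(-2\sum_{k=1}^{d-1}\tau_kL^k)$. Here $\tau_k$ is the free energy of a defect of dimension $k$, and the constant is given by a Green--Kubo formula. The proof combines explicit flows with a Perron--Frobenius theorem for a discrete Witten Laplacian on one-forms.
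\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivations}

Consider a Fokker--Planck operator with Gibbs state $e^{-f/h}$, where $f$ is a Morse function on $\R^n$. As $h\to0$, its small eigenvalues take the form
\begin{equation}\label{ek}
\lambda=z\,h\,e^{-2S/h}(1+o(1)),
\end{equation}
where $S$ is an energy barrier and $z$ is computed from the quadratic approximations at a minimum and at saddle points. This is the Eyring--Kramers law. It was proved for reversible diffusions in \cite{BGK,HKN}, and for a general class of non-reversible and degenerate ones by Bony, Le Peutrec and Michel \cite{BLM}. Recent works treat non-Gibbsian drifts \cite{Ne} and stochastic PDEs on a fixed interval \cite{BD}.

In these results the system is fixed and the temperature goes to zero. For a macroscopic sample the situation is reversed: the temperature is fixed, and transitions are rare because the volume is large. The barrier is then a free energy, a typical saddle configuration contains a positive density of thermal excitations, and there is no quadratic approximation. Sharp formulas are classical in this regime for mean-field models \cite{BdH}. Our aim is to obtain one for a short-range model.

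The basic example is the passage between the two phases of the Ising model in a box of side $L$. Its rate is $\exp(-\Theta(L^{d-1}))$ at low temperature; see \cite{Th} and the references in \cite{GS}. In dimension two, the leading term of the exponent was identified in \cite{CGMS}. Prefactors have been computed when $\beta\to\infty$, by Kim and Seo, in a fixed three-dimensional box \cite{KS1} and in planar boxes that grow with $\beta$ \cite{KS2}. They find the barrier $2L^2+2L+2$ on the cubic torus and conjecture a similar polynomial for $d\geq4$. At fixed $\beta$, we know of no published result for $d\geq3$ that goes beyond the leading order in the exponent.

\subsection{Framework and results}

We place the spins on the unit cubes of $\T^d$, where $\T=\R/L\Z$, and identify a configuration $\sigma$ with its set of plus cubes. The Gibbs measure is
\[
\mu(\sigma)\propto e^{-b|\partial\sigma|},\qquad b=2\beta,
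\]
where $|\partial\sigma|$ is the number of faces separating opposite spins. Let $n_x\in\{0,1\}$ indicate that the cube $x$ is plus, and let $p_x$ be the conditional probability of this event given the other spins. Set $c_x=p_x(1-p_x)$ and $\nabla_xf=f(\sigma^{x,+})-f(\sigma^{x,-})$. The heat-bath dynamics has generator and Dirichlet form
\[
\cL f=\sum_x(p_x-n_x)\nabla_xf,\qquad \eee(f)=\sum_x\mu\big(c_x(\nabla_xf)^2\big).
\]
We denote by $\lambda_L$ its spectral gap and by $P_t$ its semigroup.

\begin{theorem}\label{main}
Let $d\geq3$. There exists $\beta_0$ such that, for every fixed $\beta\geq\beta_0$, one has as $L\to\infty$
\begin{equation}\label{formula}
\lambda_L=\Big(\frac{2^{d-1}d!\,\mob}{\pi\chi}+o(1)\Big)\,L^{-2}\exp\Big(-2\sum_{k=1}^{d-1}\tau_kL^k\Big).
\end{equation}
The constants $\tau_k$, $\chi$ and $\mob$ are positive, finite and depend only on $\beta$ and $d$. They are defined in \eqref{tauk}, \eqref{tau1} and \eqref{GK}.
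\end{theorem}

The formula reflects the following mechanism. The new phase first forms a slab bounded by two interfaces, with surface tension $\tau_{d-1}$. An interface is rigid. To advance by one layer it must create two parallel defects of dimension $d-2$, with free energy $\tau_{d-2}$, and move them around the torus. This repeats down to a pair of one-dimensional defects, which we call \emph{steps}. Steps are rough and move diffusively. The number $\chi$ is the variance of a step per unit length, and $\mob$ is its mobility. These two numbers replace the Hessians and the unstable eigenvalue that enter $z$ in \eqref{ek}. For $d=3$, $\tau_1$ is the step free energy studied in \cite{BEF,MS}.

Our definition of $\mob$ is of the Green--Kubo type proposed by Spohn \cite{Sp}, and its positivity is part of the theorem. We have no closed formula for it. The assumption that $\beta$ is large is used throughout. We do not expect \eqref{formula} to hold above a roughening temperature.

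Let $\mu^\pm$ be $\mu$ conditioned on the sign of the magnetization.

\begin{corollary}[Metastability]\label{meta}
In the setting of Theorem \ref{main}, the dynamics started from the all-plus configuration satisfies
\[
\sup_{t\geq e^L}\Big\|P_t(+,\cdot)-\frac{1+e^{-\lambda_Lt}}2\mu^+-\frac{1-e^{-\lambda_Lt}}2\mu^-\Big\|_{TV}\longrightarrow0 .
\]
\end{corollary}

The theorem also applies, up to constants, to a differential operator of the type considered in \cite{BLM}, with $h=1$ and in growing dimension. Attach a real variable $\phi_e$ to each pair $e$ of neighboring cubes, and set
\[
V(\phi)=\frac12\sum_e\phi_e^2-\sum_x\log\cosh\Big(\sqrt\beta\sum_{e\ni x}\phi_e\Big).
\]
This potential has finite range, and its Hessian is bounded uniformly in $L$.

\begin{corollary}\label{FP}
In the setting of Theorem \ref{main}, the spectral gap of $-\Delta+\nabla V\cdot\nabla$ in $L^2(e^{-V}d\phi)$ lies between two positive multiples of $L^{-2}\exp(-2\sum_k\tau_kL^k)$, which do not depend on $L$.
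\end{corollary}

The paper is organized as follows. In Section \ref{s2}, we iterate Dobrushin's description of interfaces \cite{Do,HKZ} to treat defects of every dimension. Section \ref{s3} shows that the bottleneck consists of the configurations described above. In Section \ref{s4}, we construct flows that move a step and that close a terrace. These give the order of magnitude of $\lambda_L$. To get the constant, one must know that test functions and flows lead to the same mobility. Statements of this kind usually rest on a sharp local spectral gap, as in Varadhan's method \cite{Va}. In Section \ref{s5} we use instead a Witten Laplacian on one-forms which preserves positivity, a discrete counterpart of the operator of Helffer and Sj\"ostrand \cite{HS}. The main results are proved in Section \ref{s6}.

\section{Preliminary results}\label{s2}

The letter $C$ stands for constants depending only on $d$, and $b$ is assumed large compared with them. Constants $C_\beta$ may also depend on $\beta$. We set $R=\lceil(\log L)^{K_0}\rceil$, where $K_0$ is large and depends on $d$. An object is \emph{small} if its size is at most $R$, and \emph{large} otherwise.

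\subsection{Dilute gases}

Consider a translation invariant family of particles in $\R^k$, $k\geq2$. Each particle $p$ has a size $|p|\geq1$, an activity $z(p)$, and a support, which is a connected finite union of closed lattice cells. Particles with intersecting supports exclude each other. The gas is \emph{dilute} if
\begin{equation}\label{dilute}
\begin{aligned}
&\text{the support of $p$ has at most $C|p|$ cells and $\ell^\infty$-diameter at most $|p|/2$,}\\
&\text{at most $e^{Cn}$ particles of size $n$ contain a given vertex, and } 0\leq z(p)\leq e^{-(b-C)|p|}.
\end{aligned}
\end{equation}
By the Koteck\'y--Preiss theorem \cite{KP}, the logarithm of the partition function of any finite subfamily is the sum of weights $\Phi(K)$ over its clusters $K$. Taking as size the sum of the sizes, the clusters satisfy \eqref{dilute} with $|\Phi|$ in place of $z$. In particular, local probabilities have infinite volume limits, depend exponentially weakly on distant constraints, and have exponentially decaying correlations. The gas is also stochastically dominated by independent particles with probabilities $z(p)$.

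The \emph{hull} of a particle is its support together with the bounded components of the complement. The \emph{gas avoiding $B$} consists of the small particles whose hull does not meet $B$. Its partition function $Z(B)$ satisfies
\begin{equation}\label{ratio}
1/2\leq Z(B\cup\{x\})/Z(B)\leq1\qquad\text{for every vertex }x.
\end{equation}
On a torus we keep only small particles and small clusters, with their infinite volume weights. For sets of polynomial size this changes partition functions by factors $1+O(L^{-\infty})$, which we leave implicit.

Let $v(\Sigma)$ be the number of vertices of a lattice set $\Sigma$, and let $c=\sum_{K\ni0}|\Phi(K)|$. For $K$ meeting $\Sigma$, set $u(K,\Sigma)=\exp(v(K\cap\Sigma)|\Phi(K)|-\Phi(K))-1$. Then $0\leq u\leq e^{-(b-C)|K|}$, and
\begin{equation}\label{deco}
\exp\Big(-\sum_{K\cap\Sigma\neq\emptyset}\Phi(K)\Big)=e^{-c\,v(\Sigma)}\sum_{\mathcal K}\prod_{K\in\mathcal K}u(K,\Sigma),
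\end{equation}
where $\mathcal K$ runs over the sets of clusters meeting $\Sigma$. We call these clusters \emph{decorations}. Given $\Sigma$, they are present independently, with probabilities $u/(1+u)$. This way of making the weights positive is used in \cite{IST}.

\subsection{Walls and defects}

Label the cubes by their lowest corner. For $1\leq k<d$, we project onto the first $k$ coordinates and call the image the \emph{base}. The \emph{fiber} of a configuration over a unit cube of the base is a subset of $\Z^{d-k}$. It is \emph{flat, of height $h$}, if it equals
\[
\{(x_{k+1},\dots,x_d)\prec(h,0,\dots,0)\},
\]
where $\prec$ is the lexicographic order with $x_d$ most significant. A \emph{$k$-configuration} is one whose fibers all differ from a flat fiber in finitely many cubes. For $k=d$ every fiber is flat, and the height is $n_x\in\Z/2\Z$. A $(k-1)$-configuration is a $k$-configuration of height $1$ for $x_k\ll0$ and $0$ for $x_k\gg0$.

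The \emph{$k$-shadow} is the closed subset of the base covered by the non-flat fibers and by the faces normal to $e_1,\dots,e_k$. The height is locally constant outside it. The \emph{excess} of a lattice line is the number of faces it crosses, minus the number, $0$ or $1$, that it crosses in a flat $k$-configuration. A non-flat fiber contains a line of excess at least $2$. The \emph{main $j$-slice} is $\{x_{j+1}=\dots=x_d=0\}$.

\begin{defin}
Defects and walls are defined by descending induction on $k$.

$\star$ A $d$-defect is any configuration. It has no decoration.

$\star$ A $k$-defect carries decorations of generations $j=k+1,\dots,d$, those of generation $j$ being clusters of $j$-walls. For $j\geq k$, its $j$-support $\Sigma_j$ is the union of its $j$-shadow and of the projections of its decorations of generation larger than $j$.

$\star$ Its $k$-walls are its parts above the components of $\Sigma_k$, up to translation in $x_{k+1}$. The size of a wall is its excess plus the sizes of its decorations.

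$\star$ A $(k-1)$-defect is a $k$-defect which is a $(k-1)$-configuration and has a single $k$-wall, together with a set of clusters of $k$-walls meeting $\Sigma_k$.
\end{defin}

Thus $d$-walls are Peierls contours and $(d-1)$-defects are decorated interfaces. Let $k\geq2$. The net jump of the height across a given wall, along a line of the base, depends only on the direction of the line. A wall is \emph{separating} if this jump is $\pm1$ in one direction and $0$ in the others. If all jumps vanish, the wall can be deleted, which shifts what it encloses in the direction $x_{k+1}$. On $\T^k$ this is the case as soon as its size is less than $L^{k-1}$. Conversely, as in \cite{Do}, small walls with disjoint supports can be inserted freely.

The activity $z(p)$ of a $k$-wall is the product of the following factors: $e^{-b}$ for each unit of excess, $e^{-c_j}$ for each vertex of $\Sigma_j$ in excess of a flat configuration ($j>k$), and $u(K,\Sigma_j)$ for each decoration of generation $j$. Here $c_j$ is the constant in \eqref{deco} for the gas of $j$-walls. The next lemma justifies the induction.

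\begin{lemma}\label{count}
For $k\geq2$, the bounded $k$-walls form a dilute gas. The bounds on their number and activity also hold for $k=1$, and for walls of any size on a torus. Undecorated walls satisfy $z(p)\geq e^{-(b+C)|p|}$.
\end{lemma}

\begin{proof}
Let $Q_k$ be the support of $p$, and let $Q_{j+1}$ be the part of $\Sigma_{j+1}$ above $Q_j$. These sets have at most $C|p|$ cells, and we claim that they are connected. Let $N$ be a thin neighborhood of $Q_j$, and let $\Gamma\subset\Sigma_{j+1}$ be the boundary of the configuration in the main $(j+1)$-slice. For each component of $\Sigma_{j+1}$ above $N$, the parity of the number of faces of $\Gamma$ in a column is constant on $N$. As $\Sigma_{j+1}$ is connected, each component reaches $N\setminus Q_j$. There, $\Sigma_{j+1}$ is a single sheet of $\Gamma$. So each component is odd, and there is only one.

The connected sets $Q_j$, the faces they contain and the decorations attached to them can be chosen in at most $e^{C|p|}$ ways. The bounds on $z$ follow from the definition. Finally, a layer $\{y<x_i<y+1\}$ that meets a bounded component of the shadow contains a line of excess at least $2$ above that component. This gives the bound on the diameter.
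\end{proof}

Consider a $k$-defect over $\T^k$, with $(k+1)$-wall $P$. Its weight is $w=z(P)e^{-c_{k+1}v(\Sigma_{k+1})}\prod u$, the product being over the decorations of generation $k+1$. All factors are local, so that
\[
w=t_k^{L^k}\prod_pz(p),
\]
where $p$ runs over its $k$-walls and $|b+\log t_k|\leq1/2$. For $2\leq k<d$, we set
\begin{equation}\label{tauk}
\tau_k=-\log t_k-\sum_{K\ni0}\frac{\Phi(K)}{v(K)},
\end{equation}
the sum being over clusters of $k$-walls. Then $|\tau_k-b|\leq1$.

The \emph{skeleton} $S$ of a $k$-defect is obtained by deleting all its $k$-walls, except the large ones and those which enclose a large one. Given $S$, the deleted walls form the gas avoiding $\supp S$. The defects with skeleton $S$ have total weight $e^{-\tau_kL^k}W(S)$, where
\[
W(S)=\frac{Z(\supp S)}{Z(\emptyset)}\prod_{p\in S}z(p).
\]
A large wall has at most $L^C\leq e^{|p|}$ positions. Hence, for a given reference height,
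\begin{equation}\label{peierls}
\sum_{|S|=n}W(S)\leq e^{-(b-C)n}.
\end{equation}

\subsection{Steps}

A \emph{step} is a $1$-defect. The integers outside its $1$-support are called \emph{free}, and they cut it into \emph{pieces}. A piece $p$ has a size $|p|\geq0$, a length $l(p)\leq C|p|+1$ and a displacement $y(p)$, which is the change of height across it. Let $z(p)$ be the product of the activities of its walls. We define $\tau_1$ and $\chi$ by requiring that
\begin{equation}\label{tau1}
\varpi(p)=z(p)\,(t_1e^{\tau_1})^{l(p)}\ \text{ be a probability},\qquad \chi=\varpi(y^2)/\varpi(l).
\end{equation}
Then $|\tau_1-b|\leq1$ and $\varpi(p)\leq e^{-(b-C)|p|}$. By reflection, $\varpi(y)=0$.

We use this renewal structure as in Ornstein--Zernike theory \cite{CIV}. The random walk with increments $(l,y)$ is aperiodic, since $(1,0)$ and $(2,\pm1)$ are allowed. By the local limit theorem, it visits $(n,j)$ with probability at most $C_\beta n^{-1/2}$. For fixed $j$, this probability is equivalent to $\varpi(l)^{-1}(2\pi\chi n)^{-1/2}$. Summing over the piece that covers the origin, we find that the closed steps over $\T$, with a given position, have total weight
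\begin{equation}\label{zeta}
\zeta_L=(1+o(1))\,(2\pi\chi L)^{-1/2}e^{-\tau_1L}.
\end{equation}
The same holds for \emph{helical} steps, whose total displacement is $\pm1$. In both cases, the pieces converge locally to the stationary renewal sequence, and the oscillation of the height exceeds $L^{2/3}$ with probability $O(L^{-\infty})$.

Take two independent steps and an interval $I$. Enlarge $I$ until its endpoints are free for both steps, and let $N(I)$ be the total size of the pieces it then contains. The above bounds on the random walk give
\begin{equation}\label{tail}
\mathbb P(N(I)\geq n)\leq C_\beta\,e^{-(b-C)n+C|I|}.
\end{equation}

The \emph{box} of a piece is the smallest rectangle containing its $2$-support. Let $x_\pm$ be free integers where the step has heights $h_\pm$, and let $N$ be the total size between them. Each point $(x,y)$ of a box between them satisfies
\begin{equation}\label{box}
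|2y-h_--h_+|\leq N.
\end{equation}
Indeed, a row between $h_-$ and $h_+$ contains a face normal to $e_1$. Any other row crossed by the support contains two such faces, or is crossed by a decoration.

\subsection{Flags and gates}\label{flags}

Set $D_0=\lceil L^{1/d}\rceil$. A \emph{flag of level $k$}, $2\leq k\leq d$, is the following choice, made successively for $j=d,\dots,k+1$: a slab in $\T^j$ of thickness between $D_0$ and $L-D_0$, and one of its two faces. This face is called \emph{active} and is identified with $\T^{j-1}$. The other is \emph{passive}. We use coordinates in which the active face is $\{x_j=0\}$ and the slab lies below it. A \emph{gate} is a flag of level $2$ together with one of the two directions of $\T^2$, which we take as $e_1$. The number of gates is
\begin{equation}\label{gates}
N_L=(1+o(1))\,2\prod_{j=3}^d2jL^2=(1+o(1))\,2^{d-2}d!\,L^{2d-4}.
\end{equation}

A flag of level $k$ and a skeleton $S$ over $\T^k$ determine a random spin configuration, as follows. Insert in $S$ the walls of the gas avoiding $\supp S$. Put the resulting defect on the active face, and an independent $k$-defect with empty skeleton on the passive face. Their two $(k+1)$-walls form a skeleton over $\T^{k+1}$. Repeat up to level $d$. We denote the resulting law by $\nu_S$.

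Conversely, start from $\sigma$ with law $\mu$ and take its skeleton. If it consists of two separating walls at distance more than $R$, decorate them according to \eqref{deco}. Take the skeletons of the two defects obtained, and continue in the same way. This extends $\mu$ to the decorations. Suppose that $S$ has extent at most $R^C$ in the coordinates $x_{k+1},\dots,x_d$. Then no small cluster meets both an active and a passive defect. Hence the event that the procedure leads to the given flag, with empty passive skeletons and active skeleton $S$, has
\begin{equation}\label{mass}
\text{probability }M_kW(S)\text{ and conditional law }\nu_S,\qquad M_k=\tfrac12\exp\Big(-2\sum_{j=k}^{d-1}\tau_jL^j\Big).
\end{equation}
Here and below, we use that by \eqref{peierls} there is no large contour with probability $1-O(L^{-\infty})$. The natural unit of rate is
\begin{equation}\label{Lambda}
\Lambda=\frac{M_2\zeta_L^2}L=\frac{1+o(1)}{4\pi\chi}L^{-2}\exp\Big(-2\sum_{k=1}^{d-1}\tau_kL^k\Big).
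\end{equation}
An event is \emph{negligible} if its probability is $O(L^{-\infty})\Lambda$. The configurations within one flip of a negligible set form a negligible set.

For a gate $g$, let $A_g$ be the event that the procedure leads to two steps in the direction $e_1$, which bound a terrace of height $1$ and have small pieces and oscillations at most $L^{2/3}$. The same reduction can be performed on $\sigma$ without any decoration, by deleting for $j=d,\dots,2$ the $j$-walls that do not wind around the torus. On $A_g$, this \emph{reduced configuration} consists of two undecorated steps. We denote by $a(\sigma)$ its volume minus that of the flat configuration of the flag. We set $a=0$ when the reduction does not produce two steps.

\section{Localization near the gates}\label{s3}

\subsection{Cutting off protrusions}

A \emph{straight terrace} is a $k$-configuration over $\T^k$ of height $1$ on a slab and $0$ elsewhere. The following lemma is a variant of the minimal section argument (see \cite{BIV}).

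\begin{lemma}\label{cut}
There is $\varepsilon>0$, depending only on $d$, with the following property. Fix $\theta>0$, and a straight terrace whose slab and its complement have thickness at least $\theta L$. Let $S$ be a skeleton of size at most $2.1L^{k-1}$ which differs from it in at most $4\varepsilon(\theta L)^k$ cubes. One can associate with $S$ an integer $m\geq0$, and a skeleton $S'$ made of two separating walls at distance at least $\theta L/4$, so that

$i)$ the $S$ associated with a given $(S',m)$ have total weight at most $L^Ce^{-m}W(S')$,

$ii)$ $S$ and $S'$ differ in at most $Cm^{k/(k-1)}$ cubes,

$iii)$ if $m\leq R$ and $S\neq S'$, then $\supp S'$ contains a point at distance at least $\theta L/7$ from the faces of the slab.
\end{lemma}

\begin{proof}
For $0\leq t\leq\theta L/6$, let $Y_t\subset\T^k$ be the set of points at distance at least $\theta L/6+t$ from the faces. Let $v(t)$ be the number of cubes above $Y_t$ where $S$ differs from the terrace, and set $\gamma(t)=v(t-1)-v(t+1)$. Let $N(t)$ be the excess of $S$ above $Y_t$. The isoperimetric inequality, applied in each slice parallel to the base, gives
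\[
v(t)^{1-1/k}\leq C(N(t)+\gamma(t)).
\]
Thus $\gamma(t)>N(t)/10$ implies $v(t-1)^{1/k}-v(t+1)^{1/k}\geq1/C$. For $\varepsilon$ small, this happens for at most $\theta L/12$ values of $t$. Next, let $n(t)$ be the number of cells above $Y_t$ in the decorations of $S$ and in the sets $Q_j$ of Lemma \ref{count}. The inequality $n(t)-n(t+1)>n(t)/\log^2L$ holds for at most $C\log^3L$ values of $t$. We choose $t$ for which neither inequality holds.

Replace $S$ by the terrace above $Y_t$, and delete the decorations meeting $Y_t$. Then delete, repeatedly, the $j$-walls with $j>k$ that have become detached and the decorations that touch a modified part. The height still jumps across each of the two components of $\T^k\setminus Y_t$. Since the total size is less than $3L^{k-1}$, each component contains exactly one wall with a nonzero jump, and this wall is separating. Delete all other $k$-walls. This defines $S'$, and $m$ is $N(t)$ plus the total size of what was deleted.

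The replacement creates at most $\gamma(t)\leq N(t)/10$ faces. With \eqref{ratio}, this gives $W(S)\leq e^{-(0.9b-C)m}W(S')$. The modified parts form connected sets. Each is a whole wall of $S$, or contains one of the cells counted by $n(t)-n(t+1)\leq Cm/\log^2L$. Their positions can therefore be chosen in $e^{Cm}$ ways, and so can their shapes. Summing over $t$ gives $i)$. Point $ii)$ is the isoperimetric inequality. If $m\leq R$, no large wall has been deleted entirely, so a modified part is attached to $S'$ within distance $CR$ of $Y_t$. This is $iii)$.
\end{proof}

\subsection{Tubes}

Fix $\delta\in\,]0,1/100[$, and let $R'$ be a large power of $R$. To \emph{smooth} a configuration on $\T^k$, we partition $\T^k$ into boxes of side between $R'$ and $2R'$, and replace the spins of each box by their majority.

We define $\sigma^{(k)}$ and the tube of level $k$ by descending induction. For $k=d$, $\sigma^{(d)}$ is $\sigma$ smoothed, and a \emph{model} is a slab; we set $r=0$. For $k<d$, the previous level provides a $(k+1)$-dimensional slice and a direction in it. Then $\sigma^{(k)}$ is the restriction of $\sigma$ to the slice, smoothed separately in each layer normal to this direction. A model is a union of $r$ consecutive full layers and of a $k$-dimensional slab in an adjacent layer.

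In both cases, let $\theta L$ be the smaller of the thicknesses of the $k$-dimensional slab and of its complement. We say that $\sigma$ is in the \emph{tube of level $k$} if $\sigma^{(k)}$ differs in at most $\varepsilon(\theta L)^k$ cubes from a model with $\theta\geq\delta/2$. The full layers, the partial layer and the normal to its slab are then unique. The last two are the slice and the direction used at level $k-1$. The tubes of levels $d,\dots,2$ determine a gate.

\begin{proposition}\label{tube}
Let $2\leq k\leq d$, and suppose that $\sigma$ is in the tubes of levels larger than $k$. The following hold outside a negligible event.

$i)$ If $|\sigma^{(k)}|/L^k$ is within $L^{-1/2}$ of $\Z+\frac12$, then $\sigma$ is in the tube of level $k$.

$ii)$ If $\sigma$ is in the tube of level $k$, then $\sigma^{(k)}$ differs in $o(L^k)$ cubes from a model. Let $\theta_*L$ be the thickness of the $k$-dimensional slab of this model. If $k\geq3$, then $|\sigma^{(k-1)}|=(\theta_*+o(1))L^k$.

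$iii)$ If $k=2$ and $\sigma$ is in the tube, then $A_g$ occurs for the gate $g$ that it determines, and $a=(\theta_*+o(1))L^2$.
\end{proposition}

\begin{proof}
\emph{Step 1.} We fix the models met at the successive levels, at the cost of a factor $L^C$. We run the procedure of Section \ref{flags} with one change: at each level we apply Lemma \ref{cut} to the active skeleton, and delete the passive skeleton. Step 4 shows inductively that the lemma applies. Let $m$ be the sum of the integers it provides and of the sizes of the deleted skeletons. At level $k$ we obtain two skeletons, or one if $k=d$, of total size $n$. By Lemma \ref{cut} and \eqref{peierls}, given values of $m$ and $n$ have probability at most
\begin{equation}\label{history}
L^Ce^{-m-(b-C)n}M_k.
\end{equation}
Let $\varepsilon_1<1/10$ be a small constant depending on $d$. Since $\tau_{k-1}\leq b+1$ and $b$ is large, we may assume
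\[
n\leq(2+\varepsilon_1)L^{k-1},\qquad m\leq C_\beta L^{k-1}.
\]

\emph{Step 2.} We claim that $\sigma^{(k)}$ differs in $o(L^k)$ cubes from the corresponding slice $\eta$ of these skeletons. The cuts and deletions took place at levels larger than $k$, so they modify at most $Cm^{(k+1)/k}=o(L^k)$ cubes. A small $j$-wall modifies only the cubes above its hull.

Call a smoothing box \emph{dense} if, for one of the gases, the hulls cover a fraction at least $1/(10d)$ of it. For the two gases of level $k$ we count boxes in the base $\T^k$. Given the skeletons, each gas is dominated by independent particles, whose hulls cover a fraction less than $e^{-b}$ on average. Since $R'$ is a large power of $R$, there are more than $L^{k-1/2}$ dense boxes with conditional probability at most $\exp(-L^{k-1/2}/R^C)$. By \eqref{history}, this event is negligible. Walls of level $k$ modify at most $CR^2$ cubes in each column of the slice. Finally, at most $Cn$ boxes meet a face of $\eta$ normal to the base directions. Altogether the smoothing restores $\eta$, except in $o(L^k)+R^C(n+L^{k-1/2})$ cubes. This proves the claim.

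\emph{Step 3.} Let $u_z\leq1/2$ be the fraction of minority spins in the layer $z$ of $\eta$. The Efron--Stein inequality shows that this layer has perimeter at least $8u_z(1-u_z)L^{k-1}$. Under the assumption of $i)$, we thus have
\[
\sum_zu_z\geq\tfrac12-o(1),\qquad\sum_zu_z(1-u_z)\leq\tfrac14+\tfrac{\varepsilon_1}8.
\]
So one layer has $u_z\geq\frac12-C\varepsilon_1$, and the other $u_z$ add up to at most $C\varepsilon_1$.

In the unit torus, a set of volume $1/2$ and $\ell^1$-perimeter at most $2$ is a slab. Indeed, equality holds in the Efron--Stein inequality, so its indicator is a sum of functions of one variable, and only one of them can be nonconstant. By compactness in $BV$, the distinguished layer is as close as we wish to a slab if $\varepsilon_1$ is small. Since most fibers are flat, the majorities of the other layers are those of a model. This proves $i)$.

\emph{Step 4.} Suppose that $\sigma$ is in the tube of level $k$. By Step 2, one skeleton is close to a straight terrace in the main $(k+1)$-slice. In any other slice parallel to the base, it differs from the terrace in at most $n$ cubes. By isoperimetry, these slices contribute $Cn^{1+1/k}=o(L^k)$ cubes in all. So Lemma \ref{cut} applies, and we pass to level $k-1$.

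If $k\geq3$, \eqref{history} at level $k-1$ allows us to assume $m+n\leq C_\beta L^{k-2}$. By the $L^1$ Poincar\'e inequality on $\T^{k-1}$, each of the two new defects then differs from a flat one in at most $CLn+R^CL^{k-1}=o(L^k)$ cubes. Together with Step 2 at levels $k$ and $k-1$, this gives $ii)$.

If $k=2$, we obtain two steps. By \eqref{zeta} and \eqref{tail}, we may assume that $m\leq R$, that all pieces are small and that the oscillations are at most $L^{2/3}$. This gives $ii)$. Moreover, all passive skeletons are then empty. At each level, the two defects have transverse extent $o(L)$ and lie within $C\varepsilon\theta L$ of the faces of the model. By Lemma \ref{cut} $iii)$, nothing was cut. Hence $A_g$ occurs, which proves $iii)$.
\end{proof}

\subsection{The infinite step}

Take the stationary renewal sequence of pieces on $\Z$, and insert successively the infinite volume gases of levels $2,\dots,d$. In the resulting spin configuration, define the reduced step by deleting bounded walls. Its \emph{anchor} $q=(q',q'')\in\Z\times\Z^{d-2}$ is its position in the first flat fiber with $x_1\geq0$. We translate so that $q=0$, and sum the laws of all transverse translates. This defines a $\sigma$-finite measure $\nu$ on $\{\pm\}^{\Z^d}$, invariant under the translations $\vartheta_x$. It is ergodic, because the renewal sequence is mixing and the gases have decaying correlations.

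Let $\ddd$ be the span of the functions $\varphi\,1_{\{q(\sigma^{0,+})=j\}}$, with $\varphi$ local and $j\in\Z^{d-1}$. For $u\in\ddd$, let $U=\sum_x\vartheta_xu$. The sum $U$ and the volume $a$ are formal, but their gradients are well defined. Let $H$ be the subspace of $L^2(c_0\nu)$ of functions independent of the spin at $0$. The \emph{mobility} is
\begin{equation}\label{GK}
\mob=\inf_{u\in\ddd}\ \|\nabla_0(a+U)\|_H^2.
\end{equation}
On the torus, $U$ denotes the sum of the corresponding terms for the two steps, one of them being reflected in $x_2$.

A \emph{bulk gate} is one whose slabs have thickness in $[\delta L,(1-\delta)L]$. For such a gate $g$, let $\ggg$ be the set of $\sigma$ in the tubes leading to $g$, with $\delta\leq a/L^2\leq1-\delta$. Choose one of the two steps. For families $\xi=(\xi_x)$ of functions of $\sigma$, set
\[
\|\xi\|_L^2=\frac1L\,\mu\Big(\sum_xc_x\xi_x^2\,\Big|\,\ggg\Big),
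\]
where $x$ runs over the cubes within distance $\sqrt L$ of the anchor of this step in their own fiber. A sequence $\xi^L$ is \emph{almost local, with limit $\xi\in H$}, if
\[
\lim\|\xi^L-(\vartheta_xu)_x\|_L=\|\xi-u\|_H\qquad\text{for all }u\in\ddd\cap H.
\]

\begin{lemma}\label{local}
The following hold uniformly over bulk gates.

$i)$ Up to a negligible event, $\ggg=A_g\cap\{\delta\leq a/L^2\leq1-\delta\}$. Moreover, $\mu(\ggg)\sim(1-2\delta)L^3\Lambda$.

$ii)$ Given $\ggg$, the configuration seen from an anchor converges locally to $\nu(\cdot\,|\,q=0)$. It is asymptotically independent of $a/L^2$, which is asymptotically uniform.

$iii)$ There are radii $\rho_x$ such that a flip at $x$ modifies the reduced configuration only within distance $\rho_x$ of $x$, and not at all if $x$ is farther than $\rho_x$ from the anchors of its fiber. Given the position of $x$ relative to these anchors, $\mathbb P(\rho_x>r)\leq C_\beta e^{-r^{1/C}}$. The same holds under $\nu$.

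$iv)$ The family $\nabla(a+U)$ is almost local with limit $\nabla_0(a+U)$, and $\nu$ satisfies the DLR equations.
\end{lemma}

\begin{proof}
One inclusion in $i)$ is Proposition \ref{tube}, and the other follows from Step 2 of its proof. On this event no small cluster meets both steps. By \eqref{mass}, the steps are thus independent, with uniform positions. This gives $\mu(\ggg)\sim(1-2\delta)L^2\zeta_L^2M_2$. It also gives $ii)$, by the local convergence of the pieces and of the gases.

For $iii)$, consider the least $\rho$ such that, for all $r\geq\rho$, every wall or piece whose support comes within distance $r$ of the projection of $x$ has size at most $r^{1/C}$. Its tail is as stated, by \eqref{dilute} and \eqref{tail}. At each level, a local change affects only the walls that meet its projection, so we can take $\rho_x=C\rho$.

By $iii)$, $\nabla_x(a+U)$ is determined locally, is bounded by a power of $\rho_x$, and vanishes far from the step. With $ii)$, this proves the first claim in $iv)$. By $i)$ and $iii)$, a given flip leaves $\ggg$ with conditional probability $o(1)$. So the DLR equations pass to the limit.
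\end{proof}

\section{Construction of flows}\label{s4}

In this section we express differences of averages of a function $f$ through its gradient. We discard configurations whose walls or pieces are atypically large, as is also done for planar interfaces in \cite{GG}.

\subsection{Elementary moves}

Fix a flag of level $k$. A \emph{state} $s$ consists of a $k$-configuration $\eta$ and of sets of vertices $B_j$, $k\leq j\leq d$, in the successive bases, such that $B_{j+1}$ projects into $B_j$. The law $\nu_s$ is defined like $\nu_S$: the gas of level $j$ avoids $B_j$ and the $j$-support of the current configuration. A skeleton defines a state, in which $B_j$ records its decorations of generation larger than $j$.

Suppose that $s$ is obtained from $s_0$ by inserting small undecorated walls of levels at least $k$, with total size $n$, and by adding $n'$ vertices to the $B_j$. Then $\nu_s$ is obtained from $\nu_{s_0}$ by conditioning each gas in turn to contain these walls and to avoid at most $C(n+n')$ more vertices. By \eqref{ratio} and Lemma \ref{count},
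\begin{equation}\label{dom}
\nu_s\leq e^{(b+C)n+Cn'}\nu_{s_0}.
\end{equation}

An \emph{elementary move} either adds a vertex to one of the $B_j$, or flips a cube whose vertices all belong to $B_d$. We also use these moves backwards. A vertex in the $j$-shadow has no effect. Any other vertex is located at the point $(x,h,0,\dots,0)$ of the flat fiber above it.

\begin{lemma}\label{relax}
Suppose that $\eta$ differs in finitely many cubes from a set $\omega$ which is decreasing for the product order, for some orientation of the axes. Then these cubes can be flipped one at a time without ever increasing the number of faces.
\end{lemma}

\begin{proof}
If $\eta\setminus\omega$ is nonempty, remove a maximal element: its $d$ upper neighbors are minus. Otherwise add a minimal element of $\omega\setminus\eta$: its $d$ lower neighbors are plus.
\end{proof}

\begin{lemma}\label{move}
If an elementary move located at $x$ turns $s$ into $s'$, then for every $f$
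\[
\nu_sf-\nu_{s'}f=\sum_y\nu_s(J_y\nabla_yf),\qquad\text{with}\quad\|J_y\|_{L^2(\nu_s)}\leq Ce^{-|y-x|}.
\]
\end{lemma}

\begin{proof}
For a flip, all the gases are the same in $s$ and $s'$, and the difference is $\pm\nu_s(\nabla_xf)$.

Suppose that a vertex is added to $B_j$. The gases of lower levels do not see this move, so after conditioning on them we may assume $j=k$. Under $\nu_s$, either no hull contains the vertex, or there is an outermost wall $p$ whose hull does. The latter has probability $\varrho(p)\leq z(p)$. Denoting by $s+p$ the state with $p$ and its decorations inserted, we get
\begin{equation}\label{KS}
\nu_sf-\nu_{s'}f=\sum_p\varrho(p)\,(\nu_{s+p}f-\nu_{s'}f).
\end{equation}
We join $s+p$ to $s'$ as follows. Remove the decorations of $p$ from the $B_j$. Flatten $p$ by Lemma \ref{relax}, adding before each flip the vertices that it requires and removing them afterwards. Finally add the given vertex. This takes at most $C|p|^2$ elementary moves, all within distance $C|p|$ of $x$.

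Each intermediate configuration has excess at most $|p|$ above the hull of $p$. Deleting its detached $d$-walls, then its $(d-1)$-walls, and so on down to level $k$, returns $\eta$. So \eqref{dom} shows that all intermediate laws are at most $e^{(b+C)|p|}\nu_s$. Rewriting a term with respect to $\nu_s$ therefore multiplies the $L^2$ norm of its coefficient by at most $e^{(b+C)|p|/2}$. Since
\[
\sum_pz(p)\,C|p|^2\,e^{C|p|}\,e^{(b+C)|p|/2}\leq1/2,
\]
the iteration of \eqref{KS} converges, and yields the stated bound.
\end{proof}

\subsection{Moving a step}

Fix a gate $g$. Let
\[
\eee_g(f)=M_2\sum_SW(S)\sum_y\nu_S\big(c_y(\nabla_yf)^2\big),
\]
where $S$ runs over the pairs of steps of this gate with extent at most $R^C$ in $x_3,\dots,x_d$. Let $\eee'_g(f)$ be the same sum over all skeletons lying within distance $R^C$ of the flag in these coordinates. By \eqref{mass},
\begin{equation}\label{sum}
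\sum_g\eee_g(f)\leq(1+o(1))\eee(f),\qquad\sum_g\eee_g'(f)\leq R^C\eee(f).
\end{equation}

Take a closed step at a uniform position, and an independent helical step. Either may play the role of the left or the right boundary of the terrace. Inserting a unit kink at a free integer closes the helical step. Moving the kink to the next free integer translates one piece by $\pm e_2$, and a full turn translates the whole step. We choose the sign so that the terrace grows.

Set $\ell=(\log L)/b$, $D=\lceil4\ell/5\rceil$ and $N_x=N([x-D,x+D])$. We condition on the event that the oscillations are at most $L^{2/3}$, that $N(I)\leq C(|I|+\ell)$ for all $I$, and that
\begin{equation}\label{good}
R^3\sum_x\exp\Big(-\frac{3b}2\Big(D-\frac{N_x}2\Big)\Big)\leq1.
\end{equation}
By \eqref{tail}, the left-hand side has mean at most $L^{1-6/5+C/b+o(1)}$, and the event has probability $1-o(1)$.

The \emph{sweep} starts with the kink at the first nonnegative free integer. The two steps are placed so that the least width of the terrace, among the fibers flat for both, equals $D$. It ends after a whole number of turns, when the same is true for the complement of the terrace. By \eqref{box}, two points in boxes of different steps, with abscissas $x$ and $x'\in[x-D,x+D]$, stay at distance at least $D-N_x/2-C$. A cluster joining two points at distance $r$ has size at least $2r$. Hence \eqref{good} shows that the boxes remain disjoint, and that the clusters meeting both steps change $W$ by a factor at most $C_\beta$.

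For $\psi:[0,1]\to[0,1]$, set
\[
\Theta_\psi(f)=\E\sum\psi\big(a(S^-)/L^2\big)\,(\nu_{S^+}f-\nu_{S^-}f).
\]
The sum runs over the successive displacements of the kink. The skeletons before and after are $S^-$ and $S^+$, and $a(S^-)$ is the volume of the terrace.

\begin{proposition}\label{sweep}
$i)$ If $\psi$ is supported in two intervals of total length $\alpha$, then
\[
\Theta_\psi(f)^2\leq C_\beta(\alpha+o(1))\,\eee_g(f)/\Lambda.
\]

$ii)$ Let $\psi\in C_c^\infty(]\delta,1-\delta[)$ be nonzero. Along any sequence of bulk gates, there is an almost local family $J^L$, with limit $J\in H$, such that
\[
\Theta_\psi(f)=(1-2\delta)L^2\big\<J^L,\psi(a/L^2)\nabla f\big\>_L+o(L^2)\|\nabla f\|_L+O(L^{-\infty})\|f\|_\infty.
\]

$iii)$ For all $u\in\ddd$, $\<J,\nabla_0(a+U)\>_H=1$. In particular $0<\mob<\infty$.
\end{proposition}

\begin{proof}
Consider the passage of the kink through a piece $p$, and put $n=|p|+1$. Before and after it, the step differs in finitely many cubes from the same decreasing set: replace the fibers of $p$ by the flat fiber to their left. By Lemma \ref{relax}, we can join $S^-$ to $S^+$ by at most $Cn^C$ elementary moves, depending only on $p$, without increasing the excess. These moves take place above the box of $p$, enlarged by a constant.

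Let $s$ be an intermediate state. Drop the decorations of $p$, and delete the walls that are then detached from the step. We obtain a pair of steps $S'$ which is unchanged outside $p$. In \eqref{dom}, each unit of deleted excess costs $e^{b+C}$, while it raises the weight of $S'$ by $e^{b-C}$. Hence
\begin{equation}\label{dens}
\mathbb P(\text{shapes and position})\,\nu_s\leq C_\beta e^{Cn}\,\frac{W(S')}{L\zeta_L^2}\,\nu_{S'}.
\end{equation}
Here we have summed over the decorations of generation $2$ outside $p$, which are carried along unchanged. Given $p$, its abscissa $x$ and the index of the move, $S'$ determines the shapes, the position and the turn.

We apply Lemma \ref{move} to each move. We then fix $p$, the index of the move, and the position $y$ of the gradient relative to the piece. The Cauchy--Schwarz inequality, in the expectation and in the sums over $x$ and over the turns, bounds the corresponding term by
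\[
C_\beta\,e^{Cn-|y|}\,\big(\varpi(p)(\alpha+o(1))L^2\big)^{1/2}\Big(\frac{\eee_g(f)}{L\zeta_L^2M_2}\Big)^{1/2}.
\]
Indeed, there are $(\alpha+o(1))L$ relevant turns, and different $x$ give gradients in different fibers. These bounds are summable, since $\varpi(p)\leq e^{-(b-C)|p|}$ and there are at most $e^{Cn}$ pieces. This proves $i)$.

For $ii)$, we write the same expansion with respect to $\mu(\cdot|\ggg)$, using Lemma \ref{local} $i)$. It is a series indexed by $p$ and by the finite chains of walls arising in the iteration of \eqref{KS}. By the above estimates, it converges for $\|\cdot\|_L$ uniformly in $L$. Each term is bounded. It is a product of indicators of events concerning the walls and pieces near $x$, of ratios of local weights, and of ratios of partition functions whose constraints differ only near $x$. Each term is therefore approximated by local functions of the spins and decorations, uniformly in $L$, and converges. Given $\sigma$, the decorations are drawn generation by generation, independently and with local probabilities. So the conditional expectation given $\sigma$ is almost local. Finally, removing the conditioning that includes \eqref{good}, and evaluating $\psi$ at $a(\sigma)/L^2$, change each term by $o(1)$.

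To prove $iii)$, take $f=a+U$. Then $\nu_{S^\pm}f=a(S^\pm)+O(LR^C)$, and $a(S^\pm)$ increases along the sweep. Summation by parts gives $\Theta_\psi(f)=L^2\int\psi+o(L^2)$. By $ii)$ and Lemma \ref{local}, this also equals $L^2\<J,\nabla_0(a+U)\>\int\psi+o(L^2)$. It follows that $\|J\|^{-2}\leq\mob\leq\|\nabla_0a\|^2$.
\end{proof}

\subsection{Closing a terrace}

For a flag of level $k$, let $F_0$ and $F_1$ be the averages of $f$ under $\nu_S$, when $S$ is the empty skeleton at height $0$ and $1$. The next two lemmas compare a thin terrace with $F_0$. By symmetry, they also compare an almost complete terrace with $F_1$.

\begin{lemma}\label{pinch}
If $S$ is the initial skeleton of the sweep, then $|\E\,\nu_Sf-F_0|^2\leq L^{-1/5}\eee'_g(f)/\Lambda$.
\end{lemma}

\begin{proof}
Let $x_0$ be a fiber, flat for both steps, where the width is $D$. Remove these $D$ cubes in order, which creates at most $2D$ faces. Then flatten the fibers $x_0+1,x_0+2,\dots$ one after the other, each in the order of Lemma \ref{relax}. As the preceding fiber is already flat, no such flip increases the number of faces. We leave the decorations in the sets $B_j$, and remove them at the very end.

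At stage $i$, when $i$ fibers have been flattened, the excess has dropped by at least $2i-2D$. Indeed, each flattened fiber contained two faces normal to $e_2$, and the number of faces normal to $e_1$ has grown by at most $2D$. Each stage has at most $(i+R)^C$ moves.

Let the \emph{window} be the smallest interval with endpoints free for both steps that contains the modified fibers. If $i\geq L/2$, we take the whole circle. Its length and its content have size at most $C(i+\ell)$. Given an intermediate state $s$, drop the decorations in the window and delete the small walls so as to obtain a skeleton $S'$. The detached walls of level larger than $2$ lie above the boxes of the pieces, so they are small. As for \eqref{dens},
\[
\mathbb P(S)\,\nu_s\leq C_\beta R\,e^{2bD-2bi+C(i+\ell)}\,\frac{W(S')}{L\zeta_L^2}\,\nu_{S'}.
\]
We claim that a given $S'$ arises at stage $i$ from at most $R^Ce^{C(i+\ell)}$ skeletons $S$. It suffices to locate the window. If $i>R$, its $L^2$ positions cost less than $e^i$. If $i\leq R$ and one cube has been removed, $S'$ has a fiber in which the terrace is a row of fewer than $D$ cubes, and all such fibers lie in the window. Before the first removal, we simply take $S'=S$.

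Lemma \ref{move} and the Cauchy--Schwarz inequality now give
\[
|\E\,\nu_Sf-F_0|\leq R^Ce^{bD+C\ell}\sum_{i\geq0}e^{-(b-C)i}\Big(\frac{\eee'_g(f)}{L^2\Lambda}\Big)^{1/2}.
\]
Since $e^{bD+C\ell}\leq C_\beta L^{4/5+C/b}$, the lemma follows.
\end{proof}

\begin{lemma}\label{hole}
Let $k\geq3$ and $\|f\|_\infty\leq1$. Let $S$ be formed by two independent $(k-1)$-defects with empty skeletons, bounding a slab of thickness $D_0$. Then
\[
|\E\,\nu_Sf-F_0|\leq e^{o(L)}\big(\eee(f)/M_{k-1}\big)^{1/2}+O(L^{-\infty}).
\]
\end{lemma}

\begin{proof}
We may assume that all $(k-1)$-walls have size at most $\log^2L$. Flatten the configuration above the growing cubes $[0,r]^{k-1}\subset\T^{k-1}$, in any order within each shell. At stage $r$, let $N\geq2r^{k-1}$ be the size of the part of $S$ already erased. The new rim, the current shell and the $(k-1)$-walls meeting them have total size at most $\kappa_r=(r+1)^{k-2}D_0R^C$.

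Define $S'$ as in the previous proof, dropping the decorations of the $(k-1)$-walls that meet the modified region. For $r\geq L/2$, drop all decorations. Then
\[
\mathbb P(S)\,\nu_s\leq2e^{2\tau_{k-1}L^{k-1}}e^{-(b-C)N+Cb\kappa_r}\,W(S')\nu_{S'}.
\]
A given $S'$ comes from at most $L^Ce^{C(N+\kappa_r)}$ choices of $S$ and of the move. Moreover,
\[
\max_r\,(C\kappa_r-r^{k-1})\leq(D_0R^C)^{k-1}=o(L).
\]
There are at most $L^C$ moves. We conclude by Lemma \ref{move}, the Cauchy--Schwarz inequality and \eqref{mass}.
\end{proof}

\section{The Witten Laplacian on one-forms}\label{s5}

\subsection{Positivity}

We first work on the torus. A one-form is a function on the edges $e=(\sigma^{x,-},\sigma^{x,+})$ of the configuration space. We give $e$ the weight
\[
c(e)=\frac{\mu(\sigma^{x,-})\mu(\sigma^{x,+})}{\mu(\sigma^{x,-})+\mu(\sigma^{x,+})}.
\]
With $df=(\nabla_xf)_x$, we have $\eee(f)=\|df\|^2$, $-\cL=d^*d$ and $d^*\xi=\sum_x(n_x-p_x)\xi_x$.

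Consider a square in which only the spins at $x$ and $y$ vary. Name its vertices $\emptyset,x,y,xy$ after their plus spins, and number its edges
\[
1:\emptyset\to x,\qquad2:x\to xy,\qquad3:\emptyset\to y,\qquad4:y\to xy.
\]
Set $d\xi=\xi_1+\xi_2-\xi_3-\xi_4$. For two adjacent edges, let $\alpha_{ij}$ be $c(i)c(j)$ divided by the measure of their common vertex. The ratio $c(e)/\mu(\text{vertex})$ is the rate of the corresponding flip. The rate of a flip to plus increases with the other spins, and that of a flip to minus decreases. This says exactly that
\[
\max(\alpha_{13},\alpha_{24})\leq\min(\alpha_{12},\alpha_{34}).
\]
The inequality is strict if $x$ and $y$ are neighbors. Otherwise the four numbers are equal. We give the square the weight $\gamma$, the midpoint of the two sides, and define $\Delta=dd^*+d^*d$ on one-forms. Then $\Delta\,df=-d\cL f$. Expanding the squares, we find
\begin{align*}
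\<\xi,\Delta\xi\>={}&\|\xi\|^2+\sum\gamma\big((\xi_1-\xi_4)^2+(\xi_2-\xi_3)^2\big)\\
&-2\sum\big((\gamma-\alpha_{13})\xi_1\xi_3+(\gamma-\alpha_{24})\xi_2\xi_4+(\alpha_{12}-\gamma)\xi_1\xi_2+(\alpha_{34}-\gamma)\xi_3\xi_4\big),
\end{align*}
the sums being over all squares. Thus
\begin{equation}\label{witten}
\Delta=1-\cL'-\mathcal K.
\end{equation}
Here $\cL'$ acts on $\xi_x$ as a reversible spin flip generator on the sites $y\neq x$, with finite range rates bounded above and below. The operator $\mathcal K$ is symmetric, bounded and positivity preserving. It couples $\xi_x$ to $\xi_y$ for each neighbor $y$ of $x$.

These formulas are local, so they make sense on $\Z^d$. We identify $\xi\in H$ with the stationary form $(\vartheta_x\xi)_x$. By Lemma \ref{local}, $\cL'$ and $\mathcal K$ are symmetric on $\ddd\cap H$, and $\Delta$ maps this space into $H$. We say that $\xi\in H$ is \emph{harmonic} if $\<\xi,\Delta u\>=0$ for all $u\in\ddd\cap H$.

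Let $\xi_*$ be the projection of $\nabla_0a$ on the orthogonal complement of $\{\nabla_0U;\ u\in\ddd\}$. Then $\|\xi_*\|^2=\mob$, and $\xi_*$ is harmonic. Indeed, it is orthogonal to $dd^*u$, which is the gradient of $\sum_x\vartheta_x((n_0-p_0)u)$. It is also orthogonal to $d^*du$, being a limit of the closed forms $\nabla_0(a+U)$.

\subsection{Uniqueness of harmonic forms}

\begin{proposition}\label{PF}
If $\bar\xi\in H$ is harmonic and nonnegative, then it is a multiple of $\xi_*$.
\end{proposition}

\begin{proof}
Let $\cL'_n$ be the part of $\cL'$ that flips the spins in $[-n,n]^d$. Let $A$ be a large constant, $G_n=(A-\cL'_n)^{-1}$ and $T=A-1+\mathcal K$. The Dirichlet forms of the $\cL'_n$ increase to a closed form $\eee'$, whose domain contains $\ddd\cap H$. By monotone convergence \cite{Si}, $G_n$ converges strongly to its resolvent $G$. The operators $G$ and $T$ are symmetric and positivity preserving.

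We first show that every harmonic $\xi$ satisfies $\xi=GT\xi$. Flips do not change $q''$, so we fix its value. Let
\[
\omega_M=\min\big(1,(2-|q'(\sigma^{0,+})|/M)_+\big).
\]
By Lemma \ref{local} $iii)$, $\sum_y|\nabla_y\omega_M|$ has norm $O(M^{-1/2})$ in $H$. Let $\varphi$ be local, with $|\varphi|\leq1$. Then $G_n\varphi$ is local and bounded by $1$. For $A$ large, the standard estimate \cite[Chapter I.3]{Li} bounds $\sum_ye^{|y|}\|\nabla_yG_n\varphi\|_\infty$ uniformly in $n$. So $(\cL'-\cL'_n)G_n\varphi\to0$ uniformly. Testing the equation against $\omega_MG_n\varphi$ gives
\[
\limsup_n\big|\<\omega_M\xi-G_n(\omega_MT\xi),\varphi\>\big|\leq C_\beta\|\xi\|M^{-1/2}.
\]
Put $k=\omega_M|T\xi|$. The identity $AG_nk=k+\cL'_nG_nk$ shows that $\<G_nk,1-\omega_{M'}\>=O(M'^{-1/2})$ for $M'\geq2M$, uniformly in $n$. Hence $G_n(\omega_MT\xi)$ also converges in $L^1$. Taking the supremum over $\varphi$, we get
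\[
\|\omega_M\xi-G(\omega_MT\xi)\|_{L^1}\leq C_\beta\|\xi\|M^{-1/2},
\]
and $M\to\infty$ proves the claim.

Next, let $\xi\geq0$ be a fixed point of $GT$, and let $O=\{\xi=0\}$. Then $\eee'(\xi,u)+\<\xi,u\>=\<\mathcal K\xi,u\>$ for all $u$ in the domain of $\eee'$. Take $u=(\omega_M-\xi/t)_+$. One has $\nabla_y\xi\,\nabla_yu\leq|\nabla_y\xi||\nabla_y\omega_M|$, which is integrable and summable in $y$. As $t\to0$, Fatou's lemma gives
\[
\eee'(\xi,\omega_M1_O)\geq\<\mathcal K\xi,\omega_M1_O\>.
\]
Every term on the left is nonpositive, and the right-hand side is nonnegative. So all terms vanish. This means that $O$ is invariant under flips and, through $\mathcal K$, under translations. By ergodicity, either $\xi=0$ or $\xi>0$ almost everywhere.

We may assume $\bar\xi\neq0$, so that $T\bar\xi>0$. For any fixed point $\xi$, one has $GT|\xi|\geq|\xi|$ and
\[
\<GT|\xi|-|\xi|,T\bar\xi\>=0.
\]
Thus $|\xi|$ is a fixed point, and so are $\xi_+$ and $\xi_-$. One of these must vanish. A space in which every nonzero element has a strict sign has dimension one. Since $\xi_*\neq0$, the proposition follows.
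\end{proof}

\section{Proof of the main results}\label{s6}

By \eqref{Lambda}, Theorem \ref{main} amounts to $\lambda_L\sim2^{d+1}d!\,\mob\,\Lambda$.

\subsection{The upper bound}

Fix $u\in\ddd$. Let $\phi$ be continuous, equal to $0$ below $2\delta$ and to $1$ above $1-2\delta$, and affine in between. Set $X_1=(a+U)/L$. When $\sigma$ is in the tubes of levels larger than $k\geq2$, define
\[
X_k=\begin{cases}r+\phi(X_{k-1}/L)&\text{if $\sigma$ is in the tube of level $k$,}\\ \text{the integer nearest to }|\sigma^{(k)}|/L^k&\text{otherwise,}\end{cases}
\]
where $r$ is the number of full layers of the model. Our test function is $X_d\in[0,1]$. With probability $1-o(1)$, $\sigma^{(d)}$ is constant. Hence $\Var X_d\to1/4$.

Consider a flip between two configurations outside the negligible set of Proposition \ref{tube}. Suppose that they lie in the same tubes at levels larger than $k$. If neither is in the tube of level $k$, then $X_k$ is unchanged, by point $i)$ of that proposition. If exactly one is, then $\min(\theta_*,1-\theta_*)\leq\delta$ by point $ii)$. In this case $\phi(X_{k-1}/L)\in\{0,1\}$, and the two definitions of $X_k$ agree.

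So only flips inside the sets $\ggg$ of bulk gates contribute. There,
\[
|\nabla_xX_d|\leq(1-4\delta)^{1-d}L^{-d}|\nabla_x(a+U)|.
\]
By \eqref{gates} and Lemma \ref{local}, applied to both steps,
\[
\eee(X_d)\leq(1+C\delta+o(1))\,2^{d-2}d!\,L^{2d-4}\cdot L^3\Lambda\cdot L^{-2d}\cdot2L\,\|\nabla_0(a+U)\|_H^2.
\]
Optimizing over $u$ and letting $\delta\to0$, we obtain
\begin{equation}\label{upper}
\limsup\lambda_L/\Lambda\leq2^{d+1}d!\,\mob.
\end{equation}

\subsection{The eigenfunction}

As in \cite{Na}, there is an increasing eigenfunction. Add to any eigenfunction for $\lambda_L$ a large multiple of the magnetization. The sum $\varphi$ is increasing, and for a suitable multiple $f_0=\lim e^{\lambda_Lt}P_t\varphi$ is nonzero. Since $P_t$ preserves monotonicity, $f_0$ is increasing. We take $f$ proportional to $f_0(\sigma)-f_0(-\sigma)$, with $f(+)=1$. Then $|f|\leq1$ and $\eee(f)\leq\lambda_L$.

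\begin{lemma}\label{eigen}
With $t_0=e^L$, one has $\|P_{t_0}(+,\cdot)-\mu^+\|_{TV}\to0$ and $\mu^\pm(f)\to\pm1$.
\end{lemma}

\begin{proof}
We follow the argument of \cite{GS}. In a box of side $R$ with plus boundary condition, the mixing time is at most $e^{C_\beta R^d}\ll t_0$. By monotonicity and the cluster expansion, $P_{t_0}n_x(+)\leq\mu^+(n_x)+O(L^{-\infty})$. The magnetization is within $2$ of zero with $\mu$-probability at most $e^{-L^{d-1}}$, by \eqref{peierls} and the domination of the small contours by independent ones. So $\mu^+P_{t_0}$ is within $O(L^{-\infty})$ of $\mu^+$. The monotone coupling of the dynamics started from $+$ and from $\mu^+$ now gives the first claim. The second follows, since $P_{t_0}f(+)=e^{-\lambda_Lt_0}\to1$ by \eqref{upper}.
\end{proof}

\subsection{The lower bound}

Fix $\psi\in C_c^\infty(]\delta,1-\delta[;[0,1])$, equal to $1$ on $[2\delta,1-2\delta]$. Set
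\[
\epsilon_g^2=\eee_g(f)/\Lambda+L^{-4d}.
\]

\begin{lemma}\label{sharp}
Uniformly over bulk gates, the sweep of one of the two steps satisfies
\[
|\Theta_\psi(f)|\leq(1+o(1))\,(2\mob)^{-1/2}\epsilon_g.
\]
\end{lemma}

\begin{proof}
It suffices to prove this along a subsequence of any sequence of gates. Let
\[
\xi^L=L^2\psi(a/L^2)\nabla f/\epsilon_g\geq0.
\]
By Lemma \ref{local} $i)$, the squares of the norms $\|\xi^L\|_L$ for the two steps add up to at most $(1+o(1))/(1-2\delta)$. We choose the step with the smaller norm. After extraction, there is $\bar\xi\geq0$ in $H$, with $\|\bar\xi\|^2\leq1/(2-4\delta)$, such that $\<\xi^L,\xi'^L\>_L\to\<\bar\xi,\xi'\>$ for every almost local family $\xi'^L$ with limit $\xi'$.

We claim that $\bar\xi$ is harmonic. Let $u\in\ddd\cap H$. Test the equation $\Delta\,df=\lambda_L\,df$ against the form equal to $\psi(a/L^2)\vartheta_xu$ near the chosen step, and to zero outside $\ggg$. The contribution of the right-hand side is exponentially small. That of the boundary of $\ggg$ is $O(L^{-\infty})$, by Lemma \ref{local} $i)$ and the support of $\psi$. The commutator of $\Delta$ with $\psi(a/L^2)$ is $O(R^C/L)$, because $\sum_y|\nabla_ya|\leq LR^C$ outside a negligible event. The remaining term converges to $\<\bar\xi,\Delta u\>$, which therefore vanishes.

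By Proposition \ref{PF}, $\bar\xi=\alpha\xi_*$ for some $\alpha$, and $\alpha^2\mob\leq1/(2-4\delta)$. By Proposition \ref{sweep} $iii)$, $\<J,\xi_*\>=1$. Point $ii)$ of that proposition then gives $\Theta_\psi(f)/\epsilon_g\to(1-2\delta)\alpha$. The lemma follows.
\end{proof}

For a gate $g$, let $I_g=F_1-F_0$. The sum defining $\Theta_1$ is telescopic, so Lemma \ref{pinch} gives
\[
|I_g-\Theta_1(f)|\leq2L^{-1/10}(\eee'_g(f)/\Lambda)^{1/2}.
\]
For a bulk gate, write $\Theta_1=\Theta_\psi+\Theta_{1-\psi}$ and use Lemma \ref{sharp} and Proposition \ref{sweep} $i)$. The other gates are a fraction at most $C\delta$ of all gates, and for them we use Proposition \ref{sweep} $i)$ alone. By the Cauchy--Schwarz inequality and \eqref{sum},
\begin{equation}\label{CS}
N_L^{-1/2}\sum_gI_g\leq\big((2\mob)^{-1/2}+C_\beta\sqrt\delta+o(1)\big)(\lambda_L/\Lambda)^{1/2}+o(1).
\end{equation}

It remains to compute the left-hand side. For the unique flag of level $d$, $F_1-F_0=2-o(1)$ by Lemma \ref{eigen}. Let $k\geq3$. By \eqref{upper}, $\eee(f)/M_{k-1}\leq e^{-L}$, so the error in Lemma \ref{hole} is $O(L^{-\infty})$. The increment $F_1-F_0$ of a flag of level $k$ is thus, up to $O(L^{-\infty})$, the sum of the $L-2D_0$ increments of level $k-1$ obtained by moving one face of a slab from thickness $D_0$ to $L-D_0$. Averaging over the direction, the position and the face, we see that the mean increment is divided by $L(1+o(1))$ at each level. Hence the mean of $I_g$ is $(2+o(1))L^{2-d}$.

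By \eqref{gates}, the left-hand side of \eqref{CS} tends to $(2^dd!)^{1/2}$. Letting $\delta\to0$, we get
\[
\liminf\lambda_L/\Lambda\geq2^{d+1}d!\,\mob.
\]
With \eqref{upper}, this proves Theorem \ref{main}.\qed

\subsection{Proof of Corollaries \ref{meta} and \ref{FP}}

By Lemma \ref{eigen}, both $P_{t_0}(+,\cdot)$ and $(1+f)\mu$ are within $o(1)$ of $\mu^+$ in total variation, and $f\mu$ is within $o(1)$ of $(\mu^+-\mu^-)/2$. The semigroup contracts this norm and maps $(1+f)\mu$ to $(1+e^{-\lambda_Lt}f)\mu$. Since $\lambda_Lt_0\to0$, Corollary \ref{meta} follows.

For Corollary \ref{FP}, let $\sigma$ have law $\mu$, with spins $\pm1$. Given $\sigma$, let the $\phi_e$, $e=\{x,y\}$, be independent unit Gaussians with means $\sqrt\beta(\sigma_x+\sigma_y)$. Then $\phi$ has density proportional to $e^{-V}$. Given $\phi$, the spins are independent.

Let $\varphi$ be a function of $\phi$, and $F=\E(\varphi|\sigma)$. The Gaussian Poincar\'e inequality gives $\E\Var(\varphi|\sigma)\leq\E|\nabla\varphi|^2$. To bound $\nabla_xF$, integrate $\nabla\varphi$ along the segment joining the two means. The intermediate Gaussian densities are at most $C_\beta$ times the sum of the two extreme ones, so $\eee(F)\leq C_\beta\E|\nabla\varphi|^2$. Therefore
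\[
\Var\varphi\leq(1+C_\beta/\lambda_L)\,\E|\nabla\varphi|^2.
\]

Conversely, take $\varphi=\E(f|\phi)$. Then $\partial_{\phi_e}\varphi=\sqrt\beta\operatorname{Cov}(f,\sigma_x+\sigma_y|\phi)$, and conditional independence gives $\E|\nabla\varphi|^2\leq C_\beta\eee(f)$. The Efron--Stein inequality gives $\Var\varphi\geq\Var f-C_\beta\eee(f)$. So the gap is at most $C_\beta\lambda_L$ for large $L$. Theorem \ref{main} completes the proof.\qed

\end{document}
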